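\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cK{\mathcal K}
\def\sW{\mathsf W}
\def\sP{\mathsf P}
\def\sQ{\overline{\mathsf P}}
\def\sS{\mathsf S}
\def\sG{\mathsf G}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\title{Real-analytic realizations of all ergodic systems\\ of polynomial complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every ergodic transformation of polynomial complexity is metrically isomorphic to a volume preserving real-analytic diffeomorphism of a closed manifold, and that this fails for every faster rate of growth. In particular all ergodic interval exchanges, all primitive substitution systems and the time-one map of the horocycle flow on the modular surface have real-analytic realizations.
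\end{abstract}

\section{Introduction}

Let $T$ be an ergodic automorphism of a non-atomic Lebesgue space $(X,\mu)$. A \emph{real-analytic realization} of $T$ is a real-analytic diffeomorphism of a closed manifold which preserves a real-analytic volume form and is metrically isomorphic to $T$. The smooth realization problem \cite[Problem 7.7]{FK} asks for such a model of class $C^\infty$. It was recently shown in \cite{OA} that some transformations of zero entropy have none. So the question is now which intrinsic properties of $T$ guarantee a model.

The known realizations of abstract systems of zero entropy come mostly from the approximation by conjugation method of D.\,V.~Anosov and A.~Katok \cite{AK}. With it B.~Fayad, M.~Saprykina and A.~Windsor \cite{FSW} found non-standard smooth models of all Liouville rotations. S.~Banerjee \cite{Ba} obtained real-analytic models of some rotations on $\T^2$, by approximating step functions with entire functions. S.~Banerjee and P.~Kunde extended this to some toral translations \cite{BK1} and to uniform circular systems with fast growing parameters \cite{BK2}. Real-analytic versions of the method on other manifolds are due to B.~Fayad and A.~Katok \cite{FK2} and to P.~Berger \cite{Be}. All these constructions rest on extremely fast periodic approximation, which a system given in advance need not have.

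Our condition concerns only the number of orbit types. We say that $T$ has \emph{polynomial complexity}, with exponent $\kappa\in\{1,2,\dots\}$, if there are finite partitions $\cP_1\le\cP_2\le\cdots$, whose $T$-translates together generate the $\sigma$-algebra, with the following property. For every $j$ and all large $N$, some $N^\kappa$ atoms of $\bigvee_{i=0}^{N-1}T^{-i}\cP_j$ cover a set of measure at least $1-1/N$. This holds for every ergodic measure on a subshift with polynomially many words of each length.

\begin{theorem}\label{main}
Every ergodic transformation of polynomial complexity has a real-analytic realization on a closed connected manifold. The dimension is at most $C\kappa$, where $\kappa$ is the exponent and $C$ is an absolute constant.
\end{theorem}

No weaker bound on the growth suffices.

\begin{theorem}\label{sharp}
Suppose that $a(N)/N^\kappa\to\infty$ for every $\kappa$. There is a subshift with at most $a(N)$ words of length $N$ for all large $N$, and a non-atomic ergodic measure on it, such that the resulting system is not a factor of any volume preserving real-analytic diffeomorphism of a closed manifold.
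\end{theorem}

\begin{corollary}\label{cor}
The following systems have real-analytic realizations: every ergodic interval exchange, every aperiodic primitive substitution system, Chacon's transformation, every adding machine, and the time-one map of the horocycle flow on the modular surface.
\end{corollary}

Fayad and Katok \cite[section 7]{FK} ask for $C^\infty$ realizations of generic interval exchanges, of an adding machine and of this horocycle map. We note that the manifold in Theorem \ref{main} is produced by the construction and cannot be prescribed, and that our diffeomorphisms have fixed points, so they are not uniquely ergodic.

The proof keeps two ideas from the papers above: conjugacies which are applied and later undone \cite{AK}, and rearrangements of cubes by shears along step functions \cite{Ba,BK1}. The diffeomorphism is not built as a limit of periodic maps, however. We glue finitely many pairs of pants, multiplied by a torus, so that the branching at the saddles runs a reversible machine. Machines have been embedded in flows before \cite{Mo,CMPP}, in \cite{GMP} by thickening a graph. Ours must in addition use almost every point of the manifold and must keep exact time. The combinatorics of $T$ is stored in exponentially small Fourier coefficients of finitely many entire functions, and the machine recovers it by conjugating with high powers of a hyperbolic matrix. In time $N$ it can reach frequencies of size a power of $N$, so on a torus of large dimension it can read any polynomial amount of data. The main difficulty is that the transit times near the saddles are singular and cannot be prescribed. Proposition \ref{exact} shows how to make their side effects cancel exactly.

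\section{Preliminaries}

We write $\T=\R/\Z$ and $\N=\{0,1,\dots\}$. Distances between probability measures are in total variation.

\subsubsection*{Systems of polynomial complexity}

We first deduce Corollary \ref{cor}. Ergodic interval exchanges, primitive substitution systems and Chacon's transformation have generators with $O(N)$ names of length $N$. For an adding machine one uses the partitions into cylinders. For the horocycle map let $\cP_j$ be generated by finitely many small balls. Outside a set of measure $O(N^{-2})$, a point stays $N^{-3}$ away from their boundaries for $N$ steps, and lies in a compact set covered by $N^C$ balls of radius $N^{-6}$, with $C$ independent of $j$. Distances grow by a factor $O(N^2)$ in $N$ steps, so two such points in one ball have the same name.

In proving Theorem \ref{main} we may assume that \emph{the $\cP_1$-process is not periodic}. Indeed, if all the $\cP_j$-processes are periodic, then $X$ is an adding machine $\varprojlim\Z/q_i\Z$ with $q_i<q_{i+1}$. Partition it by the parity of the least $i$ with $\xi\not\equiv0\bmod q_i$. This process is not periodic. For $q_i\le N<q_{i+1}$ a name of length $N$ is determined by $\xi\bmod q_i$ and by at most one further position and symbol. So there are at most $N(2N+1)$ names, and we can join this partition to every $\cP_j$.

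\subsubsection*{Networks of pairs of pants}

Fix $D\ge8$, put $Y=\R\times\T^D$, and let $v_1,\dots,v_D$ be the standard basis of $\R^D$. For $\tau\in\R$ and $v\in\Z^D$ define maps of $Y$ by $R_\tau(t,x)=(t-\tau,x)$ and $\Lambda_v(t,x)=(t,x+tv)$. Then
\begin{equation}\label{conj}
\Lambda_v^{-1}R_\tau\Lambda_v(t,x)=(t-\tau,x+\tau v).
\end{equation}

For $0<p<1$ the harmonic function $h(w)=p\log|w|+(1-p)\log|w-1|$ has a single critical point $w=p$, and it is non-degenerate. The set $\Sigma_p=\{|h-h(p)|\le1\}$ is a pair of pants. The field $-\varepsilon\nabla h$ preserves area, enters through the outer circle and leaves through the two inner ones. Parametrize each circle by normalized flux $s\in\T$. With suitable origins, the flow carries $(0,p)$ and $(p,1)$ by increasing affine maps onto the intervals $(0,1)$ of the two exits. We take $\varepsilon$ so small that the circles have disjoint flow-box collars with coordinates $(s,t)$, $|t|<10$. The transit time $\tau$, as a function of the exit coordinate, satisfies
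\begin{equation}\label{saddle}
\tau(s)\le C(1+|\log\dist(s,\Z)|),\qquad |\tau^{(j)}(s)|\le C_j\dist(s,\Z)^{-j}\quad(j\ge1).
\end{equation}
To see this, take coordinates at the saddle in which the orbits are hyperbolas. Up to rescaling, the singular part of $\tau$ is $\int_s^1g(y,s/y)\,dy/y$ with $g$ smooth, and every positive power of $s\,d/ds$ maps this to a bounded function.

A \emph{split} is a product $\Sigma_p\times\T^2\times\T^D$, with the flow acting on the first factor. Its collars have coordinates $(s_1,s_2,s_3,t,x)$. We call the $s_i$ \emph{registers}; one of them is the flux coordinate of $\Sigma_p$. A \emph{merge} is a split with the flow reversed. A \emph{network} is a finite set of such pieces with a matching of all exits to all entrances. A matched pair is a \emph{wire}. The wires must carry positive weights, which at each piece are in the ratio $1:p:1-p$. Each wire also carries a \emph{gate}. This is a real-analytic family $g_s$, $s\in\T^3$, of diffeomorphisms of $Y$ which preserve the volume form, commute with $R_1$, and either preserve $t$ or equal $(t\pm\sin2\pi x_2,x)$. Gates that are not mentioned are the identity.

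Glue the two collars of each wire by $(s,t,x)\mapsto(s,g_s(t,x))$, letting the second piece begin at the image of $\{t=0\}$. The result is a closed real-analytic manifold $M$ of dimension $D+4$. Scaled by the weights, the product volume forms of the pieces agree on the collars. The flows need not agree there, but their time-one maps do, because the gates commute with $R_1$. So they define a volume preserving real-analytic diffeomorphism $f$ of $M$. We normalize the volume to be one.

A \emph{state} $\omega$ is a wire together with a point $s\in\T^3$. Almost every state has a successor $\omega'$, reached through the next piece after a transit time $\tau$. Neither $\omega'$ nor $\tau$ depends on the gates. Let $\pi_\omega:Y\to M$ be given for $|t|\le2$ by the collar coordinates before the gate, and extend it by $\pi_\omega(t+1,x)=f(\pi_\omega(t,x))$. Then
\begin{equation}\label{chart}
\pi_\omega=\pi_{\omega'}\circ R_\tau\circ g_s .
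\end{equation}
The product of the maps $R_\tau g_s$ along a path of states is the \emph{holonomy} of the path, and the sum of the $\tau$ is its \emph{duration}. In the chart $\pi_\omega$ the successive pieces along a path fill the regions between successive hypersurfaces of $Y$. Hence, if the holonomy is $R_\tau$, together they fill exactly $\{0\le t<\tau\}$.

\section{An isomorphism lemma}

The following is a variant of \cite[Lemma 4.1]{AK} and of its extension in \cite[section 3]{Ba}.

\begin{lemma}\label{iso}
Let $T_1,T_2$ be automorphisms of Lebesgue spaces $X_1,X_2$. Let $\mathcal A_k$ be finite sets, with maps $\psi_k:\mathcal A_{k+1}\to\mathcal A_k$ and $S_k:\mathcal A_k\to\mathcal A_k$, and let $\alpha^i_k:X_i\to\mathcal A_k$ be measurable. Assume:
\begin{enumerate}
\item at almost every point, $\alpha_k^i=\psi_k\alpha^i_{k+1}$ and $\alpha^i_kT_i=S_k\alpha^i_k$ for all large $k$;
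\item the distance between the laws of $\alpha_k^1$ and $\alpha_k^2$ tends to zero;
\item on a set of full measure in $X_i$, two points with the same $\alpha^i_k$ for all large $k$ coincide.
\end{enumerate}
Then $T_1$ and $T_2$ are metrically isomorphic.
\end{lemma}

\begin{proof}
By (1), $\bar\alpha^i_k=\lim_{K}\psi_k\cdots\psi_{K-1}\alpha^i_K$ exists almost everywhere and equals $\alpha_k^i$ for large $k$. The map $(\bar\alpha^i_k)_k$ into $\varprojlim\mathcal A_k$ is injective mod $0$ by (3), and the two image measures agree by (2). Both $T_i$ become the map which sends $(a_k)$ to the unique element of the inverse limit that agrees with $(S_ka_k)$ for large $k$.
\end{proof}

\section{Construction of the manifold}\label{network}

Call an integer $n\ge1$ \emph{special} if $n-1$ is zero or has odd part at most $7$, and \emph{ordinary} otherwise. Let $n_1<n_2<\cdots$ be the special integers. For large $k$,
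\begin{equation}\label{levels}
\tfrac98\,n_k\le n_{k+1}\le\tfrac54\,n_k,\qquad n_{k+1}\le\tfrac32\,n_{k-1},\qquad 2^k\asymp n_k^4 .
\end{equation}
A quantity depending on $k$ is called \emph{small} if it is $O(1/n_k)$. Small quantities are summable.

\subsubsection*{Counters and a switch}

A \emph{module} is a network with some entrances and exits left free. It is \emph{full} if almost every state on its wires lies on a path from a free entrance to a free exit.

Almost every $s\in(0,1)$ is uniquely $8^{-a}(1+7\zeta)/8$, with a \emph{counter} $a\in\N$ and a \emph{tail} $\zeta\in(0,1)$. The split with $p=1/8$ sends it to the first exit with counter $a-1$ and the same tail if $a\ge1$. If $a=0$ it sends it to the second exit with register $\zeta$.

A \emph{box} in $\N^3$ is a product of sets of the form $\{j\}$ or $j+\N$. We represent a box by a wire. For a factor $\{j\}$ the register holds only a tail. For a factor $j+\N$ it holds a tail and the excess over $j$ as its counter. The weight is proportional to the sum of $8^{-(a+b+c)}$ over the points $(a,b,c)$ of the box.

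Consider a bijection between two finite disjoint unions of boxes. Suppose that it preserves $a+b+c$ and is a translation on each of finitely many sub-boxes. Then a full module performs it and leaves the tails unchanged. Indeed, split the domain along a grid on whose cells the map is a translation. The image of a cell is a box represented by the same register contents. Split these images into the cells of a common grid, and merge the cells into the boxes of the range. The route through this module depends only on $(a,b,c)$. By feeding exits back into entrances we can iterate such a bijection. For example, iterating $(a,b,0)\mapsto(a-1,b+1,0)$ gives a full module which moves a counter from the first register to the second.

\begin{lemma}\label{switch}
Let $\gamma$ be an even permutation of a finite set $I$. There is a full module, the \emph{switch}, with entrances and exits indexed by $I$ and each representing $\N\times\{0\}\times\{0\}$, which acts as follows. It preserves the counter $a$ and the tails. It leads from entrance $i$ to exit $\gamma(i)$ if $a+1$ is special, and to exit $i$ otherwise. The route meets $O((a+1)^2)$ pieces and, up to identical copies of pieces, depends only on $a$.
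\end{lemma}

\begin{proof}
Consider the following program on triples $(a,b,c)$.

\emph{Mode 1.} If $a\ge2$, pass to $(a-2,b+1,c+1)$. If $a=0<b$, go to mode 2. Otherwise go to mode Yes if $b\le3$, and to mode No if $b>3$.

\emph{Mode 2.} If $b\ge1$, pass to $(a+1,b-1,c)$. Otherwise go to mode 1.

\emph{Modes Yes and No.} Move the units of $b$, and then those of $c$, to $a$ one at a time, and stop.

The program stops from every configuration. Started in mode 1 at $(a,0,0)$, it stops in mode Yes exactly when $a+1$ is special. So the configurations with a given sum form two finite rooted trees. Following Lange, McKenzie and Tapp \cite{LMT}, we traverse the Yes tree and then the No tree depth first, recording the first and the last visit to each vertex. The passage from one visit to the next is a bijection of the kind considered above, and every visit occurs. This gives a full module with one entrance and one exit.

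We choose the boxes so that the first visits to the starting configurations form one wire, and the first visits to the No roots form another. Take copies of the module indexed by $I$, and cross-connect them by permutations $\beta$ and $\alpha$ at these two wires. The result is $\alpha\beta$ if $a+1$ is special and $\beta\alpha$ otherwise. Relabel the exits by $(\beta\alpha)^{-1}$, and recall that every even permutation is a commutator \cite{Or}.
\end{proof}

A \emph{digit} is an element of $E=\{0,1\}^3$. A \emph{pop} is a module with one entrance and eight exits. It keeps the counter in the first register, and sends the tails $\zeta\in(0,1)^3$ to the exit $e=\lfloor2\zeta\rfloor$ with tails $2\zeta-e$. To build it, split registers 2 and 3 with $p=1/2$, move the counter to register 2, split register 1, and move the counter back. After each split we use identical copies on the two branches. A \emph{push} is a reversed pop.

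\subsubsection*{A network which traverses a tree}

Suppose we are given $m$ \emph{letters}, and for each letter $c$ two non-empty lists $\sigma(c)$ and $\sigma^*(c)$ of pairs (letter, digit). Every pair must occur exactly once among the lists $\sigma$, and exactly once among the lists $\sigma^*$. A \emph{node} $(c,n,\zeta)$ consists of a letter, a \emph{level} $n\in\N$ and an \emph{address} $\zeta\in(0,1)^3$. Nodes of level $0$ are \emph{leaves}. For $n\ge1$ the \emph{children} of the node are the nodes $(c',n-1,(e+\zeta)/2)$, where $(c',e)$ runs through $\sigma^*(c)$ if $n$ is special and through $\sigma(c)$ otherwise. Almost every node has exactly one parent.

Our network traverses the node $(c,n,\zeta)$, with $e=\lfloor2\zeta\rfloor$, as follows. It starts with counter $n$ and tails $2\zeta-e$.
\begin{enumerate}
\item Apply the \emph{opening gate} of $(c,e)$, and push $e$.
\item Apply a gate $\Lambda_{v(c)}$, pass through the \emph{echo} described below, and apply $\Lambda_{v(c)}^{-1}$.
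\item Split the counter. If $n=0$, apply the \emph{leaf gate} of $c$; at this moment $s=\zeta$. If $n\ge1$, pass through the switch with counter $n-1$ and traverse the children. Then merge the two cases.
\item Pop $e$, apply the \emph{closing gate} of $(c,e)$, and pass through the switch with counter $n$.
\end{enumerate}
Each letter has its own copy of these modules, except that the switch is shared. The index set of the switch consists of the letters and the pairs. Step 3 uses entrance $c$, and step 4 uses entrance $(c,e)$. Exit $(c,e)$ leads to step 1, and exit $c$ leads to the merge in step 3. So the switch has to perform the permutation with the cycles $(c,\sigma(c))$ or the one with the cycles $(c,\sigma^*(c))$. Both have $m$ cycles, hence the same sign, and Lemma \ref{switch} applies after relabelling the exits. The weights match, since popping a digit and decreasing the counter both divide the weight by $8$.

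The echo is a private sequence of modules: a pop, a switch, a push, and then the split and merge of step 3 with a switch on the branch $n\ge1$. These switches have $\gamma=\mathrm{id}$, and there are no gates. The echo changes nothing, and its duration $\theta_n(\zeta)$ equals the total duration of steps 1, 3 and 4 without the children.

Call a function of $\zeta$ \emph{separable} if it is a sum of three functions of one coordinate each. The sequence of pieces in the echo depends only on $n$, up to identical copies, and the time spent in a piece depends only on one register. Hence $\theta_n=\sum_l\theta_{n,l}(\zeta_l)$ is separable and does not depend on the letter. By \eqref{saddle}, with $\delta=\dist(\zeta_l,\frac12\Z)$,
\begin{equation}\label{theta}
|\theta_{n,l}|\le C(n+1)^3(1+|\log\delta|),\qquad|\theta^{(j)}_{n,l}|\le C_j(n+1)^2\delta^{-j}\quad(j\ge1).
\end{equation}
Put $\cL F(\zeta)=\sum_{e\in E}F((e+\zeta)/2)$. This operator preserves separability. Call two digits $e,e'$ \emph{antipodal} if $e+e'=(1,1,1)$. For such digits and separable $F$,
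\begin{equation}\label{pair}
F\big((e+\zeta)/2\big)+F\big((e'+\zeta)/2\big)=\tfrac14\cL F(\zeta).
\end{equation}
This identity will allow a thin subtree to reproduce the duration of a much larger one.

\subsubsection*{The letters and the gates}

Let $E_0$ be the set of digits whose first two coordinates are equal, and let $E_1=\{e^1,\dots,e^4\}$ be its complement. Each consists of two antipodal pairs. The letters are $\sW$, $\sP$, $\sQ$ and $m-3$ \emph{loop letters}. The loop letters are $\sG$, $\sS$ and the instruction letters introduced below.

Fix an order of $E$ in which $e^1,\dots,e^4$ are consecutive. The list $\sigma(c)$ consists of the eight pairs $(c,e)$ in this order, except that the order is reversed for $c=\sQ$. For a loop letter, $\sigma^*(c)$ consists of the $(c,e)$ with $e\in E_0$, and we write $[c]$ for the remaining pairs $(c,e^1),\dots,(c,e^4)$. Put
\[
\sigma^*(\sW)=(\sG,e^1),\ \sigma(\sP),\ \sigma(\sW),\ \sigma(\sQ),\ (\sG,e^2),\ (\sG,e^3),\ (\sG,e^4),\ [\sS].
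\]

Let $i<j$, and let $A$ be one of the two matrices $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)^{\pm1}$, acting on $(x_i,x_j)$. Let $v$ be an eigenvector of $A$ in this plane with eigenvalue $\lambda>1$. An \emph{amplifier} for these data uses three new instruction letters $\mathsf a,\mathsf a',\mathsf o$. Their leaf gates are $A^{-1}$, $A$ and $x\mapsto x+\Gamma(s,x)v$. Here $\Gamma$ is a real-analytic function which does not depend on $x_i,x_j$; it is chosen in section \ref{gates}. The amplifier is the list
\[
[\mathsf a],\ (\mathsf o,e^1),\ [\mathsf a'],\ (\mathsf o,e^2),\ (\mathsf o,e^3),\ (\mathsf o,e^4).
\]
A \emph{battery} is a concatenation of amplifiers, one for each choice of $i,j,A$. Let $\mathsf t^\pm$ be instruction letters with leaf gates $t\mapsto t\pm\sin2\pi x_2$. Using new letters in each battery, put
\[
\sigma^*(\sP)=\text{battery},\ [\mathsf t^+],\ \text{battery},\ [\mathsf t^-],\ \text{battery}.
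\]
The list $\sigma^*(\sQ)$ is the reverse of this one, with each letter replaced by a new instruction letter which has the inverse leaf gate.

The remaining gates belong to $\sG$ and $\sS$. Write $\Lambda=\Lambda_{v_1}$. The closing gate of $(\sG,e^1)$ and the opening gate of $(\sG,e^4)$ are $\Lambda$. The opening gate of $(\sG,e^2)$ and the closing gate of $(\sG,e^3)$ are $\Lambda^{-1}$. The closing gate of $(\sS,e)$ is a matrix acting on $(x_1,x_2)$, and the opening gate is its inverse. The matrix depends only on the antipodal pair containing $e$. The four matrices are
\[
\begin{pmatrix}0&1\\-1&2\end{pmatrix},\ \begin{pmatrix}0&-1\\1&2\end{pmatrix}\ \text{ on }E_0,\qquad
\begin{pmatrix}1&-8m\\0&1\end{pmatrix},\ \begin{pmatrix}-1&0\\0&-1\end{pmatrix}\ \text{ on }E_1 .
\]
Finally $v(\sG)=4(m-3)v_1$, $v(\sS)=v_2$, and $v(c)=0$ for all other letters. This defines $M$ and $f$, up to the choice of the functions $\Gamma$.

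\subsubsection*{Exact cancellation}

Let $\tau^c_n(\zeta)$ be the duration of the traversal of $(c,n,\zeta)$. Define $U_0=V_0=\theta_0$ and
\[
U_n=\theta_n+\cL U_{n-1},\qquad V_n=\theta_n+\epsilon_n\cL V_{n-1},
\]
where $\epsilon_n=\frac12$ for special $n$ and $\epsilon_n=1$ otherwise. Since every pair occurs in exactly one list, and by \eqref{pair},
\begin{equation}\label{times}
\sum_c\tau_n^c=2mU_n,\qquad \tau^c_n=2V_n\quad\text{for every loop letter }c.
\end{equation}

\begin{proposition}\label{exact}
For any choice of the functions $\Gamma$, the holonomy of the node $(\sW,n,\zeta)$ is $R_{\tau^{\sW}_n(\zeta)}$.
\end{proposition}

\begin{proof}
We say that a path \emph{translates by $Z$} if its holonomy is $(t,x)\mapsto(t-\tau,x+Z)$, where $\tau$ is its duration. In the next two paragraphs the opening and closing gates of the node itself are left out.

An $\sS$-node translates by a separable vector function $Z_n$. Indeed its echo contributes $\theta_nv_2$ by \eqref{conj}. By \eqref{pair}, its children with digits in $E_0$ contribute $\left(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right)\cL Z_{n-1}$, and those with digits in $E_1$, if present, contribute $\left(\begin{smallmatrix}0&-2m\\0&0\end{smallmatrix}\right)\cL Z_{n-1}$. So the second coordinate of $Z_n$ is $U_n$. Consequently the children $[\sS]$ of a $\sW$-node of special level $n$ translate by $-2m\,\cL U_{n-1}\,v_1$.

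In a $\sG$-node of ordinary level, the gates of $e^1,e^2$ enclose one passage through the switch, and so do the gates of $e^3,e^4$. The two passages have the same duration $\phi$. By \eqref{conj} they translate by $\phi v_1$ and $-\phi v_1$. So only the echoes count, and a $\sG$-node translates by $4(m-3)V_nv_1$.

The gates inside $\sP$-nodes and $\sQ$-nodes commute with every $R_\tau$, and the leaf gates of any one letter commute with each other. Hence the product of the gates in $(\sQ,n,\zeta)$ is the inverse of their product in $(\sP,n,\zeta)$.

We now use induction on $n$. Only special levels need an argument. The children $\sigma(\sP),\sigma(\sW),\sigma(\sQ)$ together have holonomy $R_\Xi$, where by \eqref{times}
\[
\Xi=2m\,\cL U_{n-1}-2(m-3)\cL V_{n-1}.
\]
They are enclosed between $\Lambda$ and $\Lambda^{-1}$, together with one passage through the switch. This gives a translation by $(\Xi+\phi)v_1$. The gates of $e^3,e^4$ give $-\phi v_1$, the four $\sG$-children give $2(m-3)\cL V_{n-1}v_1$, and $[\sS]$ gives $-2m\,\cL U_{n-1}v_1$. The sum is zero.
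\end{proof}

\subsubsection*{Blocks and their charts}

The \emph{$k$-block} with address $\zeta$ is the traversal of the eight $\sW$-children of $(\sW,n_k,\zeta)$. Let $\omega_k(\zeta)$ be its first state and $\bar\tau_k(\zeta)$ its duration. With integers $t_k$ to be fixed in Lemma \ref{est}, put
\[
\pi_k(\zeta,t,x)=\pi_{\omega_k(\zeta)}(t+t_k,x),\qquad \Delta_k=\{(\zeta,t,x):0\le t+t_k<\bar\tau_k(\zeta)\}.
\]
By Proposition \ref{exact}, $\pi_k$ is a bijection mod $0$ from $\Delta_k$ onto the part of $M$ traversed during $k$-blocks. It carries $\mathrm{const}\cdot8^{-n_k}d\zeta\,dt\,dx$ to the volume, and $t\mapsto t+1$ to $f$.

\emph{Almost every point of $M$ lies in $\pi_k(\Delta_k)$ for all large $k$.} Indeed, all our modules are full, so almost every state belongs to the traversal of a node. For almost every address, the ancestor of some level $n_k-1$ has its digit in $E_1$, and then its parent has letter $\sW$, $\sP$ or $\sQ$. From the next special level on, all ancestors have letter $\sW$.

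A $(k+1)$-block with address $\zeta$ contains $r_k=8^{n_{k+1}-n_k}$ $k$-blocks. We number them in order by $0\le b<r_k$. Their addresses are $\zeta_b=2^{n_k-n_{k+1}}(j_b+\zeta)$, with distinct $j_b\in\Z^3$. Let $Q_k(\zeta_b)$ be the product of the gates in the eight $\sP$-children of $(\sW,n_k,\zeta_b)$. By \eqref{chart} and Proposition \ref{exact},
\begin{equation}\label{transition}
\begin{gathered}
\pi_{k+1}(\zeta,\cdot)=\pi_k(\zeta_b,\cdot)\circ\Phi_{b,\zeta},\\
\Phi_{b,\zeta}(t,x)=Q_k(\zeta_b)\big(t-a_b(\zeta),\ x+(t+a_b'(\zeta))v_1\big).
\end{gathered}
\end{equation}
Here $a_b+t_{k+1}-t_k$ is the time elapsed before the $b$-th $k$-block. The number $a'_b$ is the translation due to the child $(\sG,e^1)$ of $(\sW,n_k,\zeta_b)$, minus the time elapsed before the closing gate of that child. Put
\[
h_k=\Big\lfloor\int\tau^{\sW}_{n_k}\,d\zeta\Big\rfloor,\qquad g_{k+1}=r_kh_k .
\]
The quantities $a_b,a_b',h_k,g_k$ do not depend on the functions $\Gamma$.

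\begin{lemma}\label{est}
We have $h_k\asymp8^{n_k}$, $1-g_k/h_k\asymp2^{-k}$ and $\int|\bar\tau_k-g_k|=O(2^{-k}h_k)$. There are integers $t_k=O(h_{k-1})$ such that on $[n_k^{-2},1-n_k^{-2}]^3$, for all $j\ge0$,
\[
|\partial^j(a_b-bh_k)|\le n_k^{C_j}4^{n_{k+1}},\qquad|\partial^ja'_b|\le n_k^{C_j}8^{n_{k+1}} .
\]
\end{lemma}

\begin{proof}
The digits with which a letter occurs in a list form a union of antipodal pairs. So by induction $\tau^c_n=\sum_{i\le n}\gamma^c_{n,i}\cL^{n-i}\theta_i$, with non-negative constants whose sum over $c$ is $2m$. Now
\[
\cL^p\theta_i(\zeta)=4^p\sum_{l=1}^3\ \sum_{0\le\nu<2^p}\theta_{i,l}\big(2^{-p}(\nu+\zeta_l)\big).
\]
Differentiate term by term and use \eqref{theta}. For $p\ge1$, integrating the first derivative also bounds the deviation from the mean. With $\delta=\min_l\dist(\zeta_l,\frac12\Z)$ and $n\ge2$ we obtain
\begin{equation}\label{dev}
\Big|\tau^c_n-\int\tau^c_n\Big|\le n^C4^n(1+|\log\delta|),\qquad|\partial^j\tau^c_n|\le n^{C_j}4^n\delta^{-j}\quad(j\ge1).
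\end{equation}

The recursions, \eqref{levels} and \eqref{theta} give $\int U_n\asymp8^n$, and $\int V_n\asymp2^{-k}8^n$ for $n_{k-1}\le n\le n_k$. The children of a $\sP$-node or $\sQ$-node of special level have loop letters. So $\int\tau^{\sP}_n$ and $\int\tau^{\sQ}_n$ are $O(2^{-k}8^n)$ in the same range. By \eqref{times} we get $h_k\asymp8^{n_k}$, and the list $\sigma^*(\sW)$ shows that $h_k-\int\bar\tau_k\asymp2^{-k}h_k$. For $n_k\le n<n_{k+1}$ we have $\int\tau_n^{\sW}=8^{n-n_k}(h_k+O(n^3))$. In particular $\int\bar\tau_{k+1}=g_{k+1}+O(r_kn_k^3)$. Together with \eqref{dev} this proves the first sentence.

The time before the node $(\sW,n_k,\zeta_b)$ is a sum of $O(n_k^3)$ single transit times and of the durations of $O(n_k)$ complete $\sW$-nodes. These nodes contain $b$ nodes of level $n_k$ in all. From there to the start of the block we traverse nine complete children and $O(n_k^2)$ further pieces. Let $t_{k+1}-t_k$ be the integer part of the sum of the mean durations of these nine children. All the addresses involved have the form $2^{-p}(\nu+\zeta)$ with $1\le p\le n_{k+1}$. So \eqref{saddle}, \eqref{dev} and the chain rule give the bound for $a_b$, and likewise the one for $a'_b$.
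\end{proof}

\section{Choice of the real-analytic gates}\label{gates}

A \emph{round} is a $\sP$-node of special level. We shall prescribe the product of its gates; the maps $R_\tau$ commute with these gates and can be ignored. When we deal with rounds of level $n$, a quantity is \emph{moderate} if it is $O(2^{Cn})$ for some $C$, and \emph{negligible} if it is $O(2^{-Cn})$ for every $C$. A family of smooth functions is \emph{tame} if, for every $j\ge0$, the derivatives of order $j$ are $O_j(2^{0.6jn})$.

\begin{lemma}\label{amp}
Fix an amplifier, with data $i,j,A,v$. For each large $k$ let $F_k(\zeta,x)$ be a moderate multiple of a tame function, with $n=n_k$. Assume that it has compact support in $\zeta\in(0,1)^3$ and does not depend on $x_i,x_j$. Then there is an entire function $\Gamma$ for which, in the round $(\sP,n_k,\zeta)$, the amplifier differs negligibly in $C^1$ from $x\mapsto x+F_k(\zeta,x)v$.
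\end{lemma}

\begin{proof}
A loop node of level $n_k-1$ has $\ell_k=8^{n_k-1}2^{1-k}$ leaves. Transplant $F_k$ to the cube $(e^1+(0,1)^3)/2$ of $\T^3$. Extend it so that it changes sign under translation by $(0,0,\frac12)$ and vanishes on the other six cubes. Let $G_k$ be the part of its Fourier series with frequencies at most $2^{n_k}$. It has the same symmetry, and by tameness the rest of the series is negligible in $C^1$. Put
\[
\Gamma(s,x)=\sum_k\ell_k^{-1}\lambda^{-4\ell_k}\,G_k(2^{n_k-1}s,x).
\]
The $k$-th term has frequencies at most $4^{n_k}=o(\ell_k)$, so $\Gamma$ is entire.

The node $(\mathsf o,n_k-1,\zeta')$ adds to $x$ the sum of $\Gamma(s,x)v$ over the addresses $s$ of its leaves. The term of index $k'\le k$ depends only on the address of the ancestor of level $n_{k'}-1$. If $k'<k$, these ancestors come in pairs whose addresses differ by $(0,0,\frac12)$, so this term sums to zero exactly. The term of index $k$ sums to $\lambda^{-4\ell_k}G_k(\zeta',x)$. The later terms sum to $\lambda^{-4\ell_k}$ times a function negligible in $C^1$. The first $\mathsf o$-child is conjugated by $A^{4\ell_k}$, which multiplies its translation by $\lambda^{4\ell_k}$. The other three are not conjugated and are negligible.
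\end{proof}

So, up to negligible errors, a round of level $n_k$ can perform either of the following maps.
\begin{itemize}
\item[(a)] A shear $x_i\mapsto x_i+F(\zeta,x)$, where $F$ is a moderate multiple of a tame function and does not depend on $x_i$ and on one other coordinate.
\item[(b)] The map $t\mapsto t+\ell_kF(\zeta,x)\cos2\pi x_2$, where $F$ is tame, $|F|\le1$, and $F$ does not depend on $x_2,x_4$.
\end{itemize}
For (a), write $v_i$ as a combination of the two eigenvectors. For (b), let $\vartheta=\frac1{2\pi}\arcsin(F/8)$, and let the three batteries add $\vartheta$, $-2\vartheta$ and $\vartheta$ to $x_2$.

From now on we use the coordinates $(N,u,x)\in\Z\times[0,1)\times[0,1)^D$ on $Y$, where $t+x_1=N+u$. We put $d=D-4$ and $z=(x_5,\dots,x_D)$. A \emph{$\rho$-cube} is a dyadic cube of side $2^{-\rho}$.

\begin{proposition}\label{program}
Suppose that for every large $k$ we are given an integer $\rho_{k+1}\le n_{k-1}/4$ and, for each $b<r_k$, the following data: a permutation $\Pi_b$ of the $\rho_{k+1}$-cubes of $\T^D$, acting by translations, and an integer valued function $q_b(z)=bh_k+O(h_{k-1})$ which is constant on $\rho_{k+1}$-cubes. Put
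\[
\Psi_b(N,u,x)=\big(N-q_b(z),\ 1-x_1,\ \Pi_b(u,x_2,\dots,x_D)\big).
\]
Then we can choose the functions $\Gamma$, and sets $\mathcal Z_b$ of triples $(\zeta,u,x)$ with small complements, so that the following holds uniformly in $b$. For $(\zeta,u,x)\in\mathcal Z_b$, the ball of radius $2^{-n_{k-1}}$ about $(u,x)$ lies in one $\rho_{k+1}$-cube, and on this ball $\Phi_{b,\zeta}$ differs negligibly in $C^1$ from $\Psi_b$.
\end{proposition}

\begin{proof}
Write $n=n_{k-1}$ and $\rho=\rho_{k+1}$. By \eqref{transition} we would have $\Phi_{b,\zeta}=\Psi_b$ if $Q_k(\zeta_b)$ did the following, where $\{\cdot\}$ is the fractional part:
\begin{enumerate}
\item subtract $a'_b(\zeta)$ from $x_1$;
\item add $a_b(\zeta)-q_b(z)+1-\{x_1\}$ to $t$;
\item apply $\Pi_b$;
\item subtract $\{x_1\}$ from $t$.
\end{enumerate}
The map $Q_k(\zeta_b)$ is a product of $r_{k-1}\ge2^{3n/8}$ rounds of level $n$. As $\zeta$ varies, the address of each round fills a dyadic cube of side $2^{n-n_{k+1}}\ge2^{-n/2}$. These cubes are disjoint for different rounds and for different $b$. So we may prescribe all the rounds independently, letting the unused ones be the identity. We first write the four steps as products of maps of the forms (a) and (b), without regard to smoothness. Step 1 is a shear.

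\emph{Step 3.} Let $\beta$ denote the first binary digit of $x_i$ and $\beta'$ the $\nu$-th binary digit of $x_j$, where $j\ne i$. Add $2^{-\nu}\beta$ to $x_j$, then add $\beta'/2$ to $x_i$, then subtract $2^{-\nu}\beta$ from $x_j$, each time using the current digits. These three shears exchange the two digits and change nothing else. Hence any two binary digits can be exchanged by boundedly many shears.

Exchange the first $\rho$ digits of $x_1,x_2$ with the digits in positions $\rho+1,\dots,2\rho$ of $x_3,x_4$. Then $\Pi_b$ becomes a permutation of the values of $D\rho$ digits of $x_3,\dots,x_D$. Every permutation of $\{0,1\}^L$ is a product of $2L-1$ maps, each of which flips one fixed digit according to a function of the other digits \cite{Bn}. To perform such a flip, exchange the digit with the first digit of $x_1$, add to $x_1$ a function of $x_3,\dots,x_D$ with values in $\{0,\frac12\}$, and exchange back. At the end undo the initial exchanges. This takes $O(n)$ shears, all of which permute the $2\rho$-cubes by translations.

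\emph{Steps 2 and 4.} We must add to $t$ a function $\eta(\zeta,x_1,z)$. By Lemma \ref{est} and \eqref{levels}, $|\eta|\le n^C8^n$. Let $K$ add $1/(n^2\cos2\pi x_2)$ to $x_3$, and let $H$ add $n^2\eta\,\{x_3\}\cos2\pi x_2$ to $t$. Then $H^{-1}K^{-1}HK$ adds exactly $\eta$ to $t$, provided that
\begin{equation}\label{margin}
|\cos2\pi x_2|\ge1/n,\qquad\dist(x_3,\Z)\ge10/n .
\end{equation}
The map $K$ is a shear. Since $\ell_{k-1}\ge8^nn^{-C}$, the map $H$ is a product of $\lceil2^{n/4}\rceil$ equal maps of the form (b). So there are enough rounds.

Define $\mathcal Z_b$ by three conditions: $\zeta\in[1/n,1-1/n]^3$; the numbers $u,x_i$ are at distance at least $2^{-2\rho}/n$ from $2^{-2\rho}\Z$; and \eqref{margin} holds at the start of steps 2 and 4. The complement is small. Multiply the functions above by smooth cut-offs on the scale of these margins, so that nothing changes along the orbits of the balls in the statement. In terms of $x$ and the address of a round, all these scales are at least $2^{-n/2}n^{-C}$. By Lemma \ref{est} the resulting functions satisfy the requirements of (a) and (b). We choose the $\Gamma$ by Lemma \ref{amp}.

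It remains to see that the errors do not build up. The prescribed factors, that is the shears and the maps $t\mapsto t\pm4\ell_{k-1}\sin2\pi x_2$, are moderate in number and have moderate first and second derivatives. Along the orbits in question, every product of consecutive prescribed factors has a moderate derivative. Indeed, in steps 1 and 3 the factors are local translations. In steps 2 and 4 such a product consists of boundedly many single factors and boundedly many powers of maps of the form (b). The difference between the true and the prescribed orbit is the sum of the one-step errors and the second order remainders, transported by these derivatives. By induction it stays negligible. The same expansion then applies to the derivatives.
\end{proof}

\section{Towers and words for $T$}\label{words}

Let $T$ have polynomial complexity with exponent $\kappa$. Take $d=2000(6\kappa+21)$. This fixes the network and the numbers $h_k,g_k$. We now produce the data required by Proposition \ref{program}. Indices of stages run from a large $k_0$.

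For every $G\ge2$ there is a \emph{$G$-marker}: a set $F$ of positive measure, defined by one $\cP_1$-name of length $3G$, whose return times are at least $G$. Otherwise every name of length $3G$ and positive measure would have a period less than $G$. A word of length at least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$ \cite{FW}. So consecutive windows would have the same least period, and the $\cP_1$-process would be periodic.

A \emph{phase} of modulus $J\le G$ is the time since the last visit to a $G$-marker, reduced mod $J$. Each of its values has probability at most $2/J$.

\subsubsection*{The towers}

At stage $k$ we shall choose a phase $\varphi_k$ of modulus $p_k\le2h_k^2$ and a set $B_k$. We also take an arbitrary phase $\varphi_k'$ of modulus $J_k$, where
\[
K_k=h_k^{6\kappa+20}\prod_{j<k}J_j,\qquad J_k=K_k^6\ \text{ if }k\in\cK,\qquad J_k=1\ \text{ otherwise}.
\]
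Here $\cK$ is an infinite union of pairs $\{k,k+1\}$, so sparse that $K_k\le h_k^{6\kappa+21}$ at the start of each pair. Then $K_k\le h_k^{49(6\kappa+21)}$ for all $k$. Let $\rho_k$ be the least integer with $2^{d\rho_k}\ge K_k^2$. This sequence is non-decreasing and unbounded. By the choice of $d$ and \eqref{levels}, $\rho_{k+1}\le n_{k-1}/4$ for large $k$.

Let $j(k)$ increase to infinity so slowly that the complexity bound holds for $\cP_{j(k)}$ with $N=h_k^6$. Let $\Omega_k(\xi)$ be the following record of the points $T^i\xi$, $0\le i<5h_k$: their atoms in $\cP_{j(k)}$ and, for all $j<k$, their phases $\varphi_j,\varphi'_j$ and whether they lie in $B_j$.

\begin{lemma}\label{towers}
The phases $\varphi_k$ and sets $B_k\subset B_{k-1}$ can be chosen with the following properties, where $\mu_k$ is the normalized measure on $B_k$ and $T_k$ is the induced map.
\begin{enumerate}
\item Outside a set of measure $h_k^{-3}$, $\Omega_k$ takes at most $K_k$ values.
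\item The return times to $B_k$ lie in $[g_k,4h_k]$, and $h_k\mu(B_k)=1+O(1/h_k)$.
\item Let $q_b$ be the time of the $b$-th return to $B_k$, with $q_0=0$. Outside a set of small $\mu_{k+1}$-measure, $|q_b-bh_k|\le10h_{k-1}$ for all $b<r_k$.
\item Uniformly in $b<r_k$, the law of $(\Omega_k,\varphi'_k)\circ T_k^b$ under $\mu_{k+1}$ is at a small distance from the law of $(\Omega_k,\varphi_k')$ under $\mu_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h=h_k$. By the construction below, the visits to the sets $B_j$, $j<k$, during $[0,5h)$ are determined by the earlier phases and the visits to their markers during $[-h,6h)$. If $G\le h^5$, the visits to a $G$-marker are read from a name of length $h^6$. If $G>h^5$, there are no visits, outside a set of measure $7h^{-4}$. Given the visits, a phase is determined by its initial value. Since $\prod_{j<k}p_j\le h^{20}$ by \eqref{levels}, this proves (1).

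We next find a phase which is nearly independent of $\Omega_k$. The argument is related to the entropy decrement of \cite{Ta}. There are at least $h$ primes in $[h^2,2h^2]$. Let $G$ be their product, and let $\varphi$ be a phase of modulus $G$ with $G$-marker $F$. Let $\bar\Omega$ be $\Omega_k$ with all the exceptional values in (1) identified. By the Chinese remainder theorem and the subadditivity of entropy,
\[
\sum_p\big(\log p-H(\varphi\bmod p\mid\bar\Omega)\big)\le\log G-H(\varphi)+H(\bar\Omega)\le\log(2K_k+2).
\]
So one summand is $O(n_k/h)$. We let $p_k$ be that prime and put $\varphi_k=\varphi\bmod p_k$. By Pinsker's inequality, the law of $(\Omega_k,\varphi_k)$ is within $h^{-1/3}$ of the product of the law of $\Omega_k$ and the uniform law.

Since $p_k\ge h^2$, there is a subset of $\Z/p_k\Z$ whose consecutive gaps are all $h$ or $h+1$. By averaging, it has a translate $I$ such that conditioning on $\varphi_k\in I$ changes the law of $\Omega_k$ by $O(h^{-1/3})$. Let $A_k$ be the set of points with $\varphi_k\in I$ which do not visit $F$ at the times $1,\dots,h$. The last condition removes measure at most $h/G\le h2^{-h}$, so conditioning on $A_k$ has the same property. The return times to $A_k$ lie in $[h,3h+1]$, and they equal $h$ or $h+1$ except across a visit to $F$.

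Let $B_k$ be the image of $A_k$ under the map of first entry into $B_{k-1}$ at a time $\ge0$, with $B_{k_0}=A_{k_0}$. This moves each point by at most $4h_{k-1}$ steps. As $h_k-g_k\asymp2^{-k}h_k$ and $r_k\le h_{k-1}$, we get (2) and (3).

For (4), let $\xi'$ be the first entry of $\xi$ into $B_k$. The value of $(\Omega_k,\varphi'_k)$ at $T_k^b\xi'$ is a function of $\Omega_{k+1}(\xi)$. So its law for $\xi\in A_{k+1}$, which is the law in question, is at a small distance from its law for $\xi$ distributed by $\mu$. In the latter case the density of $\xi'$ with respect to $\mu_k$ is $\mu(B_k)$ times the preceding return time. This density is at a small $L^1$ distance from $1$, and $T_k$ preserves $\mu_k$.
\end{proof}

\subsubsection*{Words and cubes}

A \emph{$k$-word} is a value of $\Omega_k$ on $B_k$. For each $b<r_k$, a $(k+1)$-word $w$ determines the return time $q_b(w)$, and also the $k$-word $w^b$ and the value $\varphi^b(w)$ of $\varphi'_k$ at that return. Call $w$ \emph{regular} if it satisfies the inequalities in (3). For regular $w$ the intervals
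\begin{equation}\label{intervals}
[q_b(w),\,q_b(w)+g_k),\qquad 0\le b<r_k,
\end{equation}
are disjoint, lie in $[0,g_{k+1})$, and cover all but a small proportion of it.

By (1), (3) and the choice of $\rho_k$, there is a map $c_k$ from the $\rho_k$-cubes of $\T^d$ to the regular $k$-words, whose law is at a small distance from the law of $\Omega_k$ under $\mu_k$. We regard $c_k$ as a function of $x\in\T^D$ which depends only on $z$.

For $k\in\cK$ we also need a map in the other direction. The $\mu_k$-measure of each value of $(\Omega_k,\varphi'_k)$ is $O(h_kK_k^{-6})$, and $\T^D$ has $O(K_k^4)$ $\rho_k$-cubes. For each word $w$, assign the values with first entry $w$ one after another to the cubes of $\T^D$ on which $c_k=w$. Move on to the next cube whenever the volume of the current one would be exceeded. The values left over have small total measure, and we assign them arbitrarily. This gives a map $\chi_k$ from values to cubes. Its law is at a small distance from the uniform law, and $c_k(\chi_k(\Omega_k,\varphi_k'))=\Omega_k$ outside a set of small $\mu_k$-measure.

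If two functions on a finite set have laws at distance $\varepsilon$, a permutation of the set makes them agree outside a proportion $\varepsilon$. So by (4), for each $b<r_k$ there is a permutation $\Pi_b$ of the $\rho_{k+1}$-cubes of $\T^D$ with the following property. Outside a small proportion of the cubes, with $w=c_{k+1}(x)$,
\begin{equation}\label{match}
c_k(\Pi_bx)=w^b,\qquad\text{and moreover}\quad\Pi_bx\in\chi_k(w^b,\varphi^b(w))\ \text{ if }k\in\cK .
\end{equation}

\section{Proof that $f$ is isomorphic to $T$}

Apply Proposition \ref{program} to these $\rho_{k+1}$ and $\Pi_b$, with $q_b(z)=q_b(c_{k+1}(z))$. This completes the definition of $M$ and $f$.

\begin{proof}[Proof of Theorem \ref{main}]
We check the hypotheses of Lemma \ref{iso}. Let $\mathcal A_k$ consist of a symbol $*$ and of the \emph{labels} $(N,w)$, where $0\le N<g_k$ and $w$ is a $k$-word. Put $S_k(N,w)=(N+1,w)$. Put $\psi_k(N,w)=(N-q_b(w),w^b)$ if $w$ is regular and $N$ lies in the $b$-th interval \eqref{intervals}. All values not defined in this way are $*$.

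On $X$, give $T^N\xi$ the label $(N,\Omega_k(\xi))$, for $\xi\in B_k$ and $0\le N<g_k$. The remaining points get $*$, and they have small measure. Hypothesis (1) follows from Lemma \ref{towers} and the Borel--Cantelli lemma. For almost every point the labels determine the $\cP_{j(k)}$-names on intervals which exhaust $\Z$. This gives hypothesis (3).

On $M$, give $\pi_k(\zeta,N,u,x)$ the label $(N,c_k(z))$, if $(\zeta,N,u,x)\in\Delta_k$ and $0\le N<g_k$. The remaining points get $*$. By Lemma \ref{est}, the symmetric difference of $\Delta_k$ and $\{0\le N<g_k\}$ has small relative measure. Hypothesis (2) therefore follows from the choice of $c_k$. Since $f$ adds one to $N$, we also get the condition on $S_k$.

Call $(\zeta,N,u,x)\in\Delta_{k+1}$ \emph{good} if, for some $b$:
\begin{itemize}
\item $N$ lies in the $b$-th interval \eqref{intervals} of the word $c_{k+1}(z)$;
\item $(\zeta,u,x)\in\mathcal Z_b$, and \eqref{match} holds at the point $(u,x_2,\dots,x_D)$;
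\item the image $(\zeta_b,\Phi_{b,\zeta}(N,u,x))$ lies in $\Delta_k$.
\end{itemize}
The first two conditions fail on a set of small measure. When they hold, the image lies in $\{0\le N<g_k\}$. The maps \eqref{transition} preserve the measures of the charts and have disjoint images for different $b$. So the third condition also fails only on a set of small measure. Hence almost every point of $M$ is represented by a good point at all large stages. By Proposition \ref{program}, the true image of a good point has the same $N$ as its image under $\Psi_b$, and lies in the same $\rho_{k+1}$-cube. With \eqref{match} this gives the condition on $\psi_k$.

It remains to check hypothesis (3) on $M$. Take two points which are good and have equal labels at all stages $k\ge k_1$, with $k_1$ large. They have the same $N$ and the same index $b$ at all these stages. The indices determine all the binary digits of the addresses, so the addresses agree too.

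Let $\{k,k+1\}\subset\cK$ with $k>k_1$. By \eqref{match}, the coordinates $x$ of the two points lie in one $\rho_k$-cube at stage $k$, and in one $\rho_{k+1}$-cube at stage $k+1$. The second fact and the formula for $\Psi_b$ show that their coordinates $u$ at stage $k$ lie in one dyadic interval of length $2^{-\rho_k}$. So at stage $k$ the two pairs $(u,x)$ lie in one $\rho_k$-cube.

Suppose that at stage $j+1$ the two pairs lie in one $\rho_{j+1}$-cube. Then $\Psi_b$ acts on both by the same isometry, so at stage $j$ they lie in one $\rho_j$-cube. Their distance is multiplied by at most $1+\varepsilon_j$, with $\varepsilon_j$ negligible. This follows from the $C^1$ estimate of Proposition \ref{program} if the distance is less than $2^{-n_{j-1}}$, and from the $C^0$ estimate otherwise. Descending from $k$ to $k_1$, we find that the distance at stage $k_1$ is $O(2^{-\rho_k})$. Since $k$ can be arbitrarily large, the two points coincide.

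So $f$ is metrically isomorphic to $T$. It is ergodic and preserves each component of $M$, so $M$ is connected. The dimension is $d+8=O(\kappa)$.
\end{proof}

\section{Polynomial growth cannot be relaxed}

The obstruction comes from the small $\varepsilon$-entropy of bounded families of analytic functions \cite{KT}.

\begin{proof}[Proof of Theorem \ref{sharp}]
By the Morrey--Grauert theorem \cite{Gr}, every closed real-analytic manifold is analytically diffeomorphic to one of countably many submanifolds $M\subset\R^q$. On each of them fix a countable family of sets $U$, dense in the measure algebra, such that the $\delta$-neighbourhood of $\partial U$ has volume $O(\delta)$. Fix also a countable dense family of absolutely continuous probability measures $\nu_0$.

A \emph{class} is given by $M$, $U$, $\nu_0$ and an integer $l$. It consists of the pairs $(f,\nu)$ such that $f$ extends holomorphically, with bound $l$, to the $1/l$-neighbourhood of $M$ in $\C^q$, and $\nu$ is an invariant probability with density at most $l$ and within $10^{-4}$ of $\nu_0$. There are countably many classes. For every $U$, each volume preserving real-analytic system on $M$ lies in a class with that $U$.

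Expand $f$ to order $O(N^2)$ at finitely many points and round the coefficients. For large $N$ this divides a class into at most $\exp(N^C)$ parts, in each of which the maps differ by at most $e^{-N^2}$ on $M$. Here $C$ depends on the class. Two maps in one part have orbits which stay $e^{-N}$ close for $N$ steps. So within a part the laws of the $U$-names of length $N$ differ by less than $10^{-3}$.

We construct words $u_i$ in the symbols $\pm1$, dealing with the $i$-th class at step $i$. Let $u_i$ have length $L_i$. Take a large integer $R$, and put $s=\lceil40(C+1)\log R\rceil$, $J=\lceil e^{s/20}\rceil$ and $N=L_iRs$. Then $J\ge N^{C+1}$. By Hoeffding's inequality there is a set $\mathcal C$ of $2J$ words $c\in\{\pm1\}^s$, with $c_1=1$, such that all cyclic correlations between distinct words are at most $\frac12$ in absolute value.

Let $\hat c$ be the concatenation of the words $c_1u_i^R,\dots,c_su_i^R$. A cyclic correlation between $\hat c$ and $\hat c'$ is a combination of two cyclic correlations between $c$ and $c'$, with coefficients of total absolute value at most one. So for $c\ne c'$, cyclic shifts of $\pm\hat c$ and of $\pm\hat c'$ differ in at least $N/4$ places. We \emph{decode} a word of length $N$ as $c$ if it differs from a cyclic shift of $\pm\hat c$ in fewer than $N/8$ places, and as $*$ if there is no such $c$.

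There are $e^{\varepsilon J}$ subsets of $\mathcal C$ of size $J$ whose uniform laws are at mutual distance at least $\frac14$, where $\varepsilon>0$ is absolute. For large $R$ this exceeds $\exp(N^C)$. So one of them, $\mathcal C'$, has its uniform law at distance at least $\frac1{10}$ from the law of the decoded $U$-name of every pair in the class. Let $u_{i+1}$ be the concatenation of the words $\hat c^{\,100}$, $c\in\mathcal C'$. Let $X$ be the subshift defined by the subwords of the $u_i$, and let $\mu$ be any ergodic measure on it.

Every point of $X$ is a concatenation of the words $\pm u_{i+1}$. So the law under $\mu$ of the decoded window of length $N$ is within $\frac1{100}$ of the uniform law on $\mathcal C'$. Suppose that $(X,\mu)$ is a factor of $(f,\nu)$. Approximate the preimage of the symbol $1$ by a set $U$ to within $10^{-3}$, and consider a class with this $U$ which contains $(f,\nu)$. By Markov's inequality, the $U$-name differs from the true window in fewer than $N/8$ places, except with probability $8\cdot10^{-3}$. So the law of the decoded $U$-name is within $0.02$ of the uniform law on $\mathcal C'$. This is a contradiction. It also follows that $\mu$ has no atoms, since a periodic orbit is a factor of a rational rotation of the circle.

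Finally we count the words of length $n$. If $L_i\le n\le RL_i$, a window meets at most two of the words $\pm u_i^R$, so there are at most $2L_i+2n\le4n$ words. If $RL_i<n\le L_{i+1}$, there are at most $4L_{i+1}=400JN\le R^{C'}$ words, where $C'$ does not depend on $R$. This is at most $a(n)$ if $R$ was chosen large enough.
\end{proof}

\end{document}
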